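\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Pointwise Convergence on the Circle]{Pointwise Convergence of the Schr\"odinger Flow on the Circle below $H^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the linear Schr\"odinger equation on the circle converge almost everywhere to their $H^s$ initial data when $s>\frac27$. The same holds for power nonlinearities in the subcritical range. The previous sufficient condition was $s>\frac13$. We also determine the largest possible Hausdorff dimension of the linear divergence set when $s\ge\frac3{10}$, and we obtain essentially sharp $L^r$ maximal estimates for $r\geq\frac{14}3$. These results follow from a new level set estimate for the periodic Schr\"odinger maximal function.
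\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the pointwise behaviour, near time zero, of solutions to
\begin{equation}\label{NLS}
\begin{cases} i\partial_t u+\Delta u=\mathcal N(u),\\ u(x,0)=f(x),\end{cases}
\qquad x\in\T:=\R/\Z,
\end{equation}
where $\mathcal N=0$ or $\mathcal N(z)=\pm|z|^{p-1}z$. By scaling, the length of the circle plays no role. The question is how small $s$ can be if every $f\in H^s$ is to be recovered almost everywhere as the limit of $u(x,t)$ when $t\to0$.

For the linear equation on $\R$ the answer is $s\ge\frac14$, by Carleson \cite{Car} and Dahlberg--Kenig \cite{DK}. On $\R^d$ the threshold is $\frac d{2(d+1)}$, by Bourgain \cite{B16}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ}. Convergence at the endpoint has been announced in \cite{OAI}.

On $\T^d$ the Strichartz estimates give convergence for $s>\frac d{d+2}$. This is due to Moyua--Vega \cite{MV} when $d=1$; see \cite[Proposition 3.1]{CLS} for general $d$. When $d\geq2$, Cen--Gao--Zhang \cite{CGZ} and Gottlieb Fenves--Tan \cite{GT} recently showed that this exponent cannot be lowered. Their constructions do not work on the circle. There the known conditions have remained those of \cite{MV}: $s>\frac13$ is sufficient and $s\ge\frac14$ is necessary. Whether $\frac13$ is also sharp is discussed as an open problem in \cite[Section 4]{GT}.

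The nonlinear problem was studied by Compaan--Luc\`a--Staffilani. On the circle, their main theorem \cite[Theorem 1.1]{CLS} gives almost everywhere convergence for $p\geq3$ and $s>\max(\frac13,\frac12-\frac2{p-1})$. Our first result goes below $\frac13$, for both the linear and the nonlinear equation. Here $u$ is the local solution recalled in Section \ref{prelim}, and the pointwise values of $u$ and $f$ are the limits of their dyadic partial Fourier sums.

\begin{theorem}\label{Main1}
Let $\frac27<s\le\frac12$ and $f\in H^s(\T)$. Assume that $\mathcal N=0$, or that $\mathcal N(z)=\pm|z|^{p-1}z$ with $p>1$ and $s>\frac12-\frac2{p-1}$. Then the solution to \eqref{NLS} satisfies
\begin{equation}\label{conv}
\lim_{t\to0}u(x,t)=f(x)\qquad\text{for a.e. }x\in\T.
\end{equation}
More precisely, convergence holds outside a set of Hausdorff dimension at most
\begin{equation}\label{dim}
\max(2-4s,\ 5-14s).
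\end{equation}
\end{theorem}

\begin{remark}
Data with $s>\frac12$ are covered by the inclusion $H^s\subset H^{1/2}$. For $1<p\le\frac{31}3$, which includes the cubic and quintic equations, the only condition for \eqref{conv} is $s>\frac27$.

For $s\ge\frac3{10}$ the bound \eqref{dim} equals $2-4s$. This is optimal for the linear equation, by the examples of Eceizabarrena--Luc\`a \cite{EL}. They proved the upper bound $3-6s$ and conjectured that $2-4s$ is the correct value. The corresponding conjecture is false in every dimension $d\ge2$ \cite{GT}.
\end{remark}

Theorem \ref{Main1} is a consequence of an estimate for exponential sums. Given an integer $N\geq2$ and coefficients with $\sum|a_n|^2\le1$, let
$$
S^*(x):=\sup_{t\in\R}\Big|\sum_{|n|\le N}a_n\,e(nx+n^2t)\Big|,\qquad e(y):=e^{2\pi iy}.
$$

\begin{theorem}\label{Main2}
Let $\varepsilon,\lambda>0$. Every $1/N$-separated subset of $\{x\in\T:S^*(x)>\lambda\}$ has at most $C_\varepsilon N^\varepsilon(N^2\lambda^{-4}+N^5\lambda^{-14})$ elements. Consequently
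\begin{equation}\label{level}
|\{S^*>\lambda\}|\lesssim_\varepsilon N^\varepsilon\Big(\frac N{\lambda^4}+\frac{N^4}{\lambda^{14}}\Big)
\end{equation}
and
\begin{equation}\label{Lr}
\|S^*\|_{L^r(\T)}\lesssim_\varepsilon N^{\max\left(\frac27,\,\frac12-\frac1r\right)+\varepsilon},\qquad 1\le r\le\infty.
\end{equation}
\end{theorem}

\begin{remark}
The closest earlier work is that of Demeter \cite{Dem}. He proved the essentially sharp bound $N^{1+\varepsilon}\lambda^{-4}$ for $\lambda\ge N^{7/20}$, and conjectured it for all $\lambda\geq N^{1/4}$. Since $\frac7{20}>\frac13$, his range does not affect the convergence threshold. Estimate \eqref{level} gives the conjectured bound for $\lambda\ge N^{3/10}$. For constant coefficients the conjecture is due to Barron \cite{Bar}; see also Baker \cite{Bak}.

Constant coefficients also show that \eqref{Lr} is sharp, up to $N^\varepsilon$, for $r\ge\frac{14}3$. The sharp estimate was previously known for $r\ge6$.
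\end{remark}

\begin{remark}
We do not prove the full conjecture, which would give convergence for all $s>\frac14$. The range $\frac14\le s\le\frac27$ remains open.
\end{remark}

Let us outline the proof. As in \cite{B93,Dem}, a $TT^*$ argument leads to a graph whose vertices are points $(x,t)$ where the sum is large. Two points are joined when, for some denominator $q\sim Q$,
$$
\|q(x-x')\|\lesssim K^{-1},\qquad \|q(t-t')\|\lesssim Q^{-1}K^{-2}.
$$
In the model case there are $N=QK$ points, $\lambda^4=NK$, all pairs are joined, and two typical denominators are coprime. Suppose that the points occupy $T$ different times. There are three steps.

First, a Fourier argument in the time variable gives $T\lesssim Q$. So each time carries $N/T\gtrsim K$ points.

Second, let $y$ be the spatial difference of two points with the same time. Every denominator $q$ used at that time satisfies $\|qy\|\lesssim1/K$. The multiples $ky$ with $k\lesssim K$ turn out to be essentially distinct at scale $1/Q$. The large sieve then leaves room for only $T/K^2$ denominators at each point.

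Third, the time of a common neighbour of $(x,t)$ and $(x',t')$ is determined by its two denominators, and these satisfy $\|qq'(t-t')\|\lesssim K^{-2}$. We show that this condition saves a factor $K^2$, up to an acceptable error. Thus $T\lesssim(T/K^2)^2K^{-2}$. It follows that $K^6\lesssim Q$, which is $\lambda\lesssim N^{2/7}$.

The graph, and the idea of counting common neighbours in it, come from \cite{Dem}. The first step is a variant of Bourgain's divisor argument \cite{B93}. The second step, and its use in the third, are the new ingredients; combining short multiples with the divisor bound is a device familiar from the methods of Vinogradov and Burgess. Common factors of the denominators are handled by maximizing a weighted edge count, in the spirit of the GCD graphs of \cite{KM}. Finally, we pass to the nonlinear equation through $X^{s,b}$ spaces, as in \cite{CLS}.

\subsection{Notations and terminology}
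We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. We write $A\lessapprox B$ if $A\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$, and $A\approx B$ if also $B\lessapprox A$. The \emph{divisor bound} says that a nonzero integer of size $N^{O(1)}$ has $\lessapprox1$ divisors. The distance from $y$ to $\Z$ is $\|y\|$. For $N=2,4,\dots$, the projection to the frequencies $N/2<|n|\le N$ is $P_N$, and $P_1$ projects to $|n|\le 1$. A function on $\Z$ is \emph{positive definite} if it is the Fourier transform of a finite positive measure on $\T$.

\section{Preliminaries}\label{prelim}

Let $\|F\|_{X^{s,b}}:=\|e^{-it\Delta}F\|_{H^b_t(\R;H^s_x(\T))}$, and let $X^{s,b}_\delta$ be the space of restrictions to $0\le t\le\delta$. The only fact that we need about the nonlinear flow is the following.

\begin{lemma}\label{LWP}
Let $p>1$, $\max(0,\frac12-\frac2{p-1})<s\le\frac12$ and $f\in H^s(\T)$. For some $\delta>0$ and $b>\frac12$, the contraction principle gives a solution $u\in X^{s,b}_\delta$ of \eqref{NLS}.
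\end{lemma}

\begin{proof}
For $p\ge3$ this is \cite[Lemma 3.4]{CLS} and the paragraph that follows it. For $1<p<3$ we have $|\mathcal N(u)-\mathcal N(v)|\lesssim(1+|u|^2+|v|^2)|u-v|$. Bourgain's embedding $X^{0,3/8}\subset L^4$ \cite{B93} and its dual give, for $\frac12<b<\frac58$ and $\delta\le1$,
$$
\|\mathcal N(u)-\mathcal N(v)\|_{X^{0,-3/8}_\delta}\lesssim\big(1+\|u\|_{X^{0,b}_\delta}^2+\|v\|_{X^{0,b}_\delta}^2\big)\|u-v\|_{X^{0,b}_\delta}.
$$
As for the cubic equation, this yields a solution map into $X^{0,b}_\delta$ which is Lipschitz on a given ball of $L^2$, with $\delta$ depending on the ball. The map commutes with translations, so
$$
\|u(\cdot+h)-u\|_{X^{0,b}_\delta}^2\lesssim\|f(\cdot+h)-f\|_{L^2}^2.
$$
Integrating against $|h|^{-1-2s}dh$ and using Plancherel's theorem gives $u\in X^{s,b}_\delta$.
\end{proof}

For an integer $H\geq1$ we use the normalized Fej\'er kernel
$$
F_H(y):=\Big|\frac1H\sum_{k=1}^He(ky)\Big|^2,\qquad \widehat F_H(k)=\frac1H\Big(1-\frac{|k|}H\Big)_+ .
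$$
It satisfies $F_H(y)\ge\frac13$ for $\|y\|\le\frac1{2H}$, and $F_H(y)\lesssim(1+H\|y\|)^{-2}$. Let $\nu$ be a finite positive measure on $\T$ and let $X\geq1$. Integrating $F_{\lceil 2X\rceil}(y-y')$ against $\nu\otimes\nu$ gives the large sieve inequality in the form
\begin{equation}\label{LS}
\sum_{|n|\le X}|\widehat\nu(n)|^2\lesssim X\,\nu(\T)\sup_{|I|\le1/X}\nu(I),
\end{equation}
where $I$ runs over arcs.

For $Q,K\ge1$, let $\MM(Q,K)$ be the set of $(x,t)\in\T^2$ for which there are coprime integers $a,q$ with
\begin{equation}\label{arc}
Q\le q<2Q,\qquad\|t-a/q\|\le(QK)^{-2},\qquad\|qx\|\le K^{-1}.
\end{equation}
The next lemma is a version of the classical major arc bound.

\begin{lemma}\label{kernel}
The kernel $\mathcal K(x,t):=\sum_{n\in\Z}e^{-\pi n^2/N^2}e(nx+n^2t)$ satisfies
$$
|\mathcal K|\lesssim N^{1/2}\Big(1+\sum_{Q,K}K^{1/2}\,\one_{\MM(Q,K)}\Big),
$$
where the sum is over dyadic $Q,K\ge1$ with $QK\le N$.
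\end{lemma}

\begin{proof}
By Dirichlet's theorem, $|t-a/q|\le1/(qN)$ for some coprime $a,q$ with $1\le q\le N$. Put $\zeta=N^{-2}-2i(t-a/q)$ and $\kappa=(qN|\zeta|)^{-1}$. Then
$$
\tfrac13\le\kappa\le N/q,\qquad\operatorname{Re}\zeta^{-1}=(q\kappa)^2,\qquad|t-a/q|\le(q\kappa)^{-2}.
$$
Poisson summation gives
$$
\mathcal K(x,t)=\frac1{q\,\zeta^{1/2}}\sum_{b\in\Z}\Big(\sum_{n\bmod q}e\Big(\frac{an^2+bn}q\Big)\Big)e^{-\pi(x-b/q)^2/\zeta}.
$$
The Gauss sums have modulus at most $\sqrt{2q}$. Therefore
$$
|\mathcal K(x,t)|\lesssim(N\kappa)^{1/2}e^{-\kappa^2\|qx\|^2}\lesssim(N\kappa_0)^{1/2},\qquad\kappa_0:=\min(\kappa,\|qx\|^{-1}).
$$
If $\kappa_0\ge1$, choose dyadic $Q,K$ with $Q\le q<2Q$ and $K\le\kappa_0<2K$. Then $QK\le N$ and $(x,t)\in\MM(Q,K)$.
\end{proof}

We close this section with the estimate behind the third step of the outline.

\begin{lemma}\label{key}
Let $1\le v\le2N$ be an integer, $J\ge2$ and $\kappa>0$. Let $\phi:\Z\to[0,1]$ be positive definite, with $\phi\ge\kappa$ on a set $\V\subset\{1,\dots,2v\}$. Put $U=\sum_{|n|\le4v}\phi(n)$ and
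$$
A(b)=\#\{n\in\V:0<\|nb/v\|\le1/J\},\qquad b\in\Z/v\Z.
$$
Then there is a function $A'\geq0$ on $\Z/v\Z$ such that
$$
A(b)\lessapprox\frac U{\kappa J}+A'(b),\qquad\sum_{b\bmod v}A'(b)^2\lessapprox\frac{v|\V|}{\kappa J}.
$$
\end{lemma}

\begin{proof}
Suppose first that all elements of $\V$ are coprime to $v$. Define
$$
\Psi(c)=\sum_n\Big(1-\frac{|n|}{4v}\Big)_+\phi(n)\,e(nc/v).
$$
Positive definiteness gives $\Psi\ge0$. Also $\Psi(0)\le U$ and $\sum_{c\bmod v}\Psi(c)\le4v$. With $H=\lfloor J/2\rfloor$,
$$
\kappa A(b)\lesssim\sum_n\Big(1-\frac{|n|}{4v}\Big)_+\phi(n)F_H(nb/v)\lesssim\frac UJ+\frac1J\sum_{0<|k|<H}\Psi(kb).
$$
Let $A'(b)=A(b)$ if the last term exceeds $U/J$, and $A'(b)=0$ otherwise. Then
$$
\sum_bA'(b)^2\lesssim\frac1{\kappa J}\sum_bA(b)\sum_{0<|k|<H}\Psi(kb)\le\frac1{\kappa J}\sum_{n\in\V}\ \sum_{c\bmod v}\Psi(c)\,m(n,c),
$$
where $m(n,c)$ counts the triples $(b,k,l)$ with
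$$
0<|k|<H,\qquad0<|l|\le v/J,\qquad kb\equiv c,\qquad nb\equiv l\pmod v.
$$
For such a triple, $kl\equiv nc\pmod v$ and $0<|kl|<v/2$. So $n$ and $c$ determine the nonzero integer $kl$, and there are $\lessapprox1$ pairs $(k,l)$. Since $n$ is invertible modulo $v$, the value of $l$ determines $b$. Hence $m(n,c)\lessapprox1$, which settles this case.

In general, split $\V$ according to $d=\gcd(n,v)$. Apply the first case with $v/d$, $n/d$ and $\phi(d\,\cdot)$ in place of $v$, $n$ and $\phi$. This does not increase $U$. Lifting the resulting function $A'_d$ from $\Z/(v/d)\Z$ to $\Z/v\Z$ multiplies its sum of squares by $d$. Now take $A'=\sum_{d\mid v}A_d'$ and use the divisor bound.
\end{proof}

\section{Convergence Results}

\subsection{The Linear Schr\"odinger Equation on $\T$ (Theorem \ref{Main2})}

The maximal estimate rests on the following counting statement.

\begin{proposition}\label{count}
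Let $Z\subset\T^2$ consist of $M\geq1$ points whose first coordinates are $1/N$-separated, and put $D=N/M$. Let $Q,K\ge1$ satisfy $QK\le N$, and define $\rho$ by
$$
\rho M^2=\#\{(z_1,z_2)\in Z^2:z_1-z_2\in\MM(Q,K)\}.
$$
Then
\begin{equation}\label{countest}
\rho^2K\lessapprox D+(D^2N)^{1/7}.
\end{equation}
\end{proposition}

Its proof occupies Section \ref{SecCount}.

\begin{proof}[Proof of Theorem \ref{Main2}]
Take $M$ points of $\{S^*>\lambda\}$ that are $1/N$-separated. For each one choose a time at which the sum exceeds $\lambda$ in modulus. This gives a set $Z\subset\T^2$. For suitable unimodular $c_z$, the Cauchy--Schwarz inequality yields
$$
M^2\lambda^2\le\sum_{|n|\le N}\Big|\sum_{z=(x,t)\in Z}c_z\,e(nx+n^2t)\Big|^2\le e^\pi\sum_{z,z'\in Z}|\mathcal K(z-z')|.
$$
By Lemma \ref{kernel} and Proposition \ref{count}, $\lambda^4/N\lessapprox D+(D^2N)^{1/7}$. Thus $D\gtrapprox\min(\lambda^4/N,\lambda^{14}/N^4)$, which is the stated bound for $M$.

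The arcs of radius $1/N$ around a maximal separated subset cover $\{S^*>\lambda\}$, so \eqref{level} follows. Since $S^*\lesssim N^{1/2}$, integrating \eqref{level} against $\lambda^{11/3}d\lambda$ over $N^{2/7}\le\lambda\lesssim N^{1/2}$ gives $\int(S^*)^{14/3}\lessapprox N^{4/3}$. This is \eqref{Lr} for $r=\frac{14}3$. The other exponents follow from H\"older's inequality and the $L^\infty$ bound.
\end{proof}

\subsection{The NLS Equation on $\T$ (Theorem \ref{Main1})}

\begin{proof}[Proof of Theorem \ref{Main1}]
The number \eqref{dim} is less than $1$. Take $\alpha\le1$ larger than it, so that
$$
s_\alpha:=\max\Big(\frac{2-\alpha}4,\frac{5-\alpha}{14}\Big)<s.
$$
Let $\mu$ be a positive Borel measure on $\T$ with $\mu(I)\le|I|^\alpha$ for all arcs $I$. The covering used above gives
$$
\mu\{S^*>\lambda\}\lessapprox N^{2-\alpha}\lambda^{-4}+N^{5-\alpha}\lambda^{-14}.
$$
Integrating over $\lambda\geq N^{s_\alpha}$, we get $\|S^*\|_{L^1(\mu)}\lessapprox N^{s_\alpha}$. Summing over dyadic $N$,
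\begin{equation}\label{summed}
\int\sum_N\sup_t|e^{it\Delta}P_Ng|\,d\mu\lesssim\|g\|_{H^s}.
\end{equation}

In the linear case, and in the nonlinear case by Lemma \ref{LWP}, $u$ agrees on $[0,\delta]$ with some $F\in X^{s,b}$, $b>\frac12$. Fourier inversion in time and the Cauchy--Schwarz inequality give
$$
F(t)=\int_\R e^{i\theta t}e^{it\Delta}g_\theta\,d\theta,\qquad\int_\R\|g_\theta\|_{H^s}\,d\theta\lesssim\|F\|_{X^{s,b}}.
$$
By \eqref{summed}, the Borel set
$$
\mathcal D=\Big\{x:\sum_N\sup_{0\le t\le\delta}|P_Nu(x,t)|=\infty\Big\}
$$
is null for every such $\mu$. Frostman's lemma shows that $\dim_H\mathcal D\le\alpha$. For $x\notin\mathcal D$, the series $\sum_NP_Nu(x,\cdot)$ of continuous functions converges uniformly on $[0,\delta]$. Hence $u(x,\cdot)$ is continuous there, with value $f(x)$ at $t=0$. Letting $\alpha$ decrease to \eqref{dim} finishes the proof.
\end{proof}

\section{Counting Results (Proposition \ref{count})}\label{SecCount}

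Fix $0<\gamma<\frac1{10}$. Constants may now depend on $\gamma$, and we may assume that $N$ is large in terms of $\gamma$. We write $A\preceq A'$ if $A\lesssim N^{C\gamma}A'$ with an absolute constant $C$. Since $\gamma$ is arbitrary, it suffices to prove \eqref{countest} with $\preceq$ in place of $\lessapprox$. As $D\geq1$, we may assume that $K\ge100$ and $\rho>0$. Put
$$
\eta=(QK)^{-2}.
$$

\subsection{Regularization of the Graph}

Consider the bipartite graph on two copies of $Z$, called sides $1$ and $2$, whose edges are the pairs $\ee=(z_1,z_2)$ with $z_1-z_2\in\MM(Q,K)$. The two sides play symmetric roles, because $\MM(Q,K)=-\MM(Q,K)$. Distinct fractions with denominators below $2Q$ are more than $4\eta$ apart. So each edge has a unique fraction $a/q\in\T$ as in \eqref{arc}. We call $q=q(\ee)$ its \emph{denominator}.

Suppose that we are given integer-valued functions $g_1,g_2:Z\to[1,2Q]$. For each integer $1\le g\le2Q$, fix a partition of $\T$ into arcs with lengths in $[g\eta/2,g\eta]$. Two points $(x,t)$ and $(\tilde x,\tilde t)$ of $Z$ lie in the same \emph{$i$-class} if $g_i$ takes the same value $g$ at both, and $gt$, $g\tilde t$ belong to the same arc of this partition. In that case
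\begin{equation}\label{class}
\tilde t-t\in g^{-1}\Z+[-\eta,\eta].
\end{equation}
We call $g$ the \emph{modulus} of the class. For an edge $(z_1,z_2)$, we write $\tau_i$ for the $i$-class of $z_i$. Throughout, $\{i,j\}=\{1,2\}$.

\begin{lemma}\label{reg}
There are functions $g_1,g_2$, numbers $G_i,T_i\geq1$, and a set $E$ of $\gtrapprox N^{-2\gamma}\rho M^2$ edges, with the following properties for $i=1,2$.
\begin{enumerate}
\item[(i)] Every edge of $E$ satisfies
$$
g_i(z_i)\mid q,\qquad G_i\le g_i(z_i)<2G_i,\qquad M/T_i\le|\tau_i|<2M/T_i.
$$
\item[(ii)] For each of the maps $\ee\mapsto z_i$, $\ee\mapsto\tau_i$, $\ee\mapsto(\tau_i,z_j)$ and $\ee\mapsto(z_i,q)$, any two nonempty fibres in $E$ have cardinalities whose ratio is $\approx1$.
\item[(iii)] Let $1\le q'<2Q$ be an integer. Among the edges of $E$ with a given endpoint $z_i$, the proportion with $\gcd(q',q/g_i(z_i))>N^\gamma$ is $\lessapprox N^{-\gamma^2}$.
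\end{enumerate}
\end{lemma}

\begin{proof}
Given $g_1,g_2$, let $E^*$ be the set of edges for which both $g_1(z_1)$ and $g_2(z_2)$ divide $q$. Give such an edge the weight $(g_1(z_1)g_2(z_2))^\gamma$. Choose $g_1,g_2$ so that the total weight $\Phi$ of $E^*$ is maximal. Comparison with $g_1=g_2=1$ shows that $\Phi\ge\rho M^2$. Replacing a single value $g_i(z)$ by $dg_i(z)$ cannot increase $\Phi$. Hence, among the edges of $E^*$ with $z_i=z$, those with $dg_i(z)\mid q$ carry at most a fraction $d^{-\gamma}$ of the weight.

Pigeonhole the dyadic sizes of $g_i(z_i)$, of $|\tau_i|$, and of the weights in $E^*$ of the eight fibres through an edge. This leaves a set of weight at least $\Phi/L$, where $L\lesssim(\log N)^{12}$. Now repeatedly delete any nonempty fibre whose remaining weight is less than $1/(16L)$ times its weight in $E^*$. Each fibre is deleted at most once, so the total loss is at most $8\Phi/(16L)$. Let $E$ be what remains.

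On $E$ the weights are comparable to each other and are at most $(2N)^{2\gamma}$. This gives the lower bound for $|E|$, as well as (i) and (ii). Moreover, at a given endpoint $z_i$, the proportion of edges of $E$ with $dg_i(z_i)\mid q$ is $O(Ld^{-\gamma})$. Summing over the divisors $d>N^\gamma$ of $q'$ proves (iii).
\end{proof}

From now on, only the elements of $E$ are called edges, and we redefine $\rho:=|E|/M^2$. This changes $\rho$ by a factor $\preceq1$. Points and classes that meet an edge are called \emph{active}. There are at most $T_i$ active $i$-classes.

Two edges joining the same pair of classes have the same denominator. Indeed, let their fractions be $a/q$ and $\tilde a/\tilde q$. By \eqref{class}, $\tilde a/\tilde q$ is within $4\eta$ of a multiple of $1/q$, and so equals it. Thus $\tilde q\mid q$, and by symmetry $\tilde q=q$.

For an $i$-class $\tau$ and a point $w$ on side $j$, the \emph{cell} $C(\tau,w)$ is the set of neighbours of $w$ in $\tau$. By Lemma \ref{reg}(ii) there are numbers $\rho_i\le1$ and $R_i\geq1$ such that:
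\begin{itemize}
\item every nonempty cell on side $i$ has $\approx\rho_iM/T_i$ elements;
\item the edges at an active point on side $i$ have $\approx R_i$ different denominators, each of which accounts for a proportion $\approx1/R_i$ of them.
\end{itemize}
Every active point has degree $\gtrapprox\rho M$, and every active $i$-class meets $\gtrapprox|E|/T_i$ edges. At most $T_iM$ pairs $(\tau,w)$ give a nonempty cell on side $i$, so
\begin{equation}\label{rhoi}
\rho_i\gtrapprox\rho.
\end{equation}

Finally, set
\begin{equation}\label{param}
W=\rho^2K,\quad B=\frac WD,\quad Q_i=\frac Q{G_i},\quad Y_i=\frac{\rho_i^2Q_iK}{DT_i},\quad V_i=\frac{Q_i}{WY_i}.
\end{equation}
If $B<N^{4\gamma}$ there is nothing to prove. We therefore assume that
\begin{equation}\label{large}
K\ge\rho K\ge W\ge B\ge N^{4\gamma}.
\end{equation}

\subsection{The Number of Times}

\begin{lemma}\label{times}
If $R_1\ge R_2$, then $Y_1\gtrapprox BR_1/R_2$.
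\end{lemma}

\begin{proof}
Let $T\le T_1$ be the number of active $1$-classes. In each such class $\tau$ fix a point, and let $t_\tau$ be its time. Let $\Sigma$ be the number of triples $(q,\tau,\tilde\tau)$ such that $Q\le q<2Q$, the active $1$-classes $\tau,\tilde\tau$ have moduli dividing $q$, and $\|q(t_\tau-t_{\tilde\tau})\|\le8Q\eta$.

Given $\tau$, there are $\gtrapprox R_1$ values of $q$ for which an edge with denominator $q$ joins $\tau$ to some point $w$. This point has $\gtrapprox\rho M/R_2$ edges with denominator $q$, and they reach $\gtrapprox\rho T_1/(\rho_1R_2)$ classes $\tilde\tau$. If $t_w$ is the time of $w$, then \eqref{class} shows that all these classes, including $\tau$, satisfy $\|q(t_{\tilde\tau}-t_w)\|\le4Q\eta$. Hence
$$
\Sigma\gtrapprox T\,\frac{\rho T_1R_1}{\rho_1R_2}.
$$

For the upper bound, let $\mu_g$ be the sum of the unit masses at $gt_\tau$, over the active $1$-classes of modulus $g$. It gives mass $O(1)$ to each arc of length $g\eta$. With $H=\lfloor1/(16Q\eta)\rfloor\sim QK^2$, majorizing by $F_H$ gives
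$$
\Sigma\lesssim\frac1H\sum_{Q\le q<2Q}\ \sum_{|k|<H}\Big|\sum_{g\mid q}\widehat\mu_g(kq/g)\Big|^2.
$$
The terms with $k=0$ contribute $O(T^2/K^2)$. For the others we use the Cauchy--Schwarz inequality in $g$, the divisor bound for $q$ and for $n=kq/g$, and then \eqref{LS}. Their contribution is
$$
\lessapprox\frac1H\sum_g\ \sum_{0<|n|\le2QH/g}|\widehat\mu_g(n)|^2\lesssim\sum_g\frac Qg\,\mu_g(\T)\le Q_1T.
$$
Therefore $\rho T_1R_1/(\rho_1R_2)\lessapprox T_1/K^2+Q_1$. The left side is at least $\rho T_1$, so by \eqref{large} the term $T_1/K^2$ can be absorbed. This gives $Y_1\gtrapprox\rho\rho_1KR_1/(DR_2)$, and \eqref{rhoi} finishes the proof.
\end{proof}

\subsection{The Denominators at a Point}

We next show that, if $Y_i$ is large, most denominators at a point are captured by a small positive definite function.

\begin{lemma}\label{majorant}
Assume that $Y_i\ge N^{3\gamma}$, and put $\kappa_i=N^{-3\gamma}\rho_i^2$. For each active point $z$ on side $i$ there is a positive definite function $\phi_z:\Z\to[0,1]$ with
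\begin{equation}\label{mass}
\sum_{|n|\le8Q_i}\phi_z(n)\preceq\kappa_iV_i,
\end{equation}
such that all but $o(|E|)$ edges satisfy
\begin{equation}\label{captured}
\phi_{z_i}\big(q/g_i(z_i)\big)\ge\kappa_i.
\end{equation}
In particular, $R_i\preceq V_i$.
\end{lemma}

\begin{proof}
Fix an active $i$-class $\tau$, of modulus $g$. For a point $w$ joined to $\tau$, write $C_w=C(\tau,w)$. Let $gr_w$ be the common denominator of the edges between $w$ and $\tau$, so that $Q_i/2\le r_w\le2Q_i$. Put
$$
\sigma=N^{-\gamma}\rho_i^2|\tau|.
$$

\emph{Step 1: most pairs of neighbours are good.}
Call a pair $(w,w')$ \emph{good} if
$$
|C_w\cap C_{w'}|\ge2\sigma\qquad\text{and}\qquad\gcd(r_w,r_{w'})\le N^\gamma.
$$
Choose an active $z\in\tau$ uniformly, and then two independent uniform neighbours $w,w'$ of $z$. Suppose that $\tau$ has $m$ active points and is joined to $m'$ points. The degree of $z$ is then $\approx m'\rho_i|\tau|/m$. So each triple $(z,w,w')$ has probability
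$$
\lessapprox\frac m{(m'\rho_i|\tau|)^2}\le\frac1{m'^2\rho_i^2|\tau|}.
$$
At most $2\sigma m'^2$ possible triples have $|C_w\cap C_{w'}|<2\sigma$, since $z$ lies in this intersection. Together with Lemma \ref{reg}(iii), this gives
\begin{equation}\label{goodpairs}
\PP\big((w,w')\text{ is not good}\big)\lessapprox N^{-\gamma}+N^{-\gamma^2}.
\end{equation}

\emph{Step 2: short multiples are spread out.}
Fix an active $z=(x,t)\in\tau$. For $\tilde z=(\tilde x,\tilde t)\in\tau$ put $y(\tilde z)=g(\tilde x-x)$. If $w$ is a neighbour of $z$, then by \eqref{arc}
\begin{equation}\label{small}
\|r_w\,y(\tilde z)\|\le2/K\qquad\text{for }\tilde z\in C_w.
\end{equation}
Let $(w,w')$ be a good pair of neighbours of $z$, and write $r=r_w$, $r'=r_{w'}$. For $\tilde z\in C_w\cap C_{w'}$, lift $y=y(\tilde z)$ to $\R$. Let $b,b'$ be the integers nearest to $ry,r'y$, and set
$$
\ell(\tilde z)=br'-b'r.
$$
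This integer does not depend on the lift, and $|\ell|\le8Q/K$.

The value of $\ell$ determines $b\bmod r$ up to $\gcd(r,r')\le N^\gamma$ choices. In turn, $b\bmod r$ confines $g\tilde x$ to an arc of length $4/(rK)$. By separation, this leaves at most $4N/(rK)+g\lesssim N/(Q_iK)$ points $\tilde z$. By \eqref{param}, $N/(Q_iK)\sim N^\gamma\sigma/Y_i$. Therefore
\begin{equation}\label{ellfibre}
\text{each value of $\ell$ is taken by }O(N^{2\gamma}\sigma/Y_i)\text{ points}.
\end{equation}
Since $Y_i\ge N^{3\gamma}$, the set
$$
\beta_{ww'}=\{\tilde z\in C_w\cap C_{w'}:\ell(\tilde z)\ne0\}
$$
has at least $\sigma$ elements.

Let $H=\lfloor K/8\rfloor$, and let $I$ be an arc of length at most $1/(8Q_i)$, centred at $\theta$. Suppose that $\tilde z\in\beta_{ww'}$, $0<|k|<H$ and $ky\in I$. Then $|ky-n-\theta|\le1/(16Q_i)$ for some integer $n$. By \eqref{small},
$$
|kb-rn-r\theta|\le\tfrac14+\tfrac18,\qquad|kb'-r'n-r'\theta|\le\tfrac14+\tfrac18.
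$$
Hence $\theta$ determines the integers $kb-rn$ and $kb'-r'n$. So it also determines the nonzero integer
$$
k\ell=(kb-rn)r'-(kb'-r'n)r.
$$
The divisor bound and \eqref{ellfibre} now give
\begin{equation}\label{spread}
\#\{(k,\tilde z):0<|k|<H,\ \tilde z\in\beta_{ww'},\ ky(\tilde z)\in I\}\lessapprox N^{2\gamma}\sigma/Y_i.
\end{equation}

\emph{Step 3: the function $\phi_z$.}
Keep $z$ fixed and average over independent uniform neighbours $w,w'$. Define
$$
\chi=\EE\Big[\one_{(w,w')\text{ good}}\,\frac{\one_{\beta_{ww'}}}{|\beta_{ww'}|}\Big],\qquad
\nu=\sum_{\tilde z\in\tau}\ \sum_{k\ne0}\chi(\tilde z)\widehat F_H(k)\,\delta_{ky(\tilde z)},\qquad\phi_z=|\widehat\nu|^2.
$$
Both $\chi$ and $\nu$ have total mass at most $1$. Thus $\phi_z$ is positive definite with values in $[0,1]$. By \eqref{spread}, $\nu(I)\lessapprox N^{2\gamma}/(KY_i)$ whenever $|I|\le1/(8Q_i)$. Then \eqref{LS} and \eqref{rhoi} give
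$$
\sum_{|n|\le8Q_i}\phi_z(n)\preceq\frac{Q_i}{KY_i}=\rho^2V_i\preceq\kappa_iV_i,
$$
which is \eqref{mass}.

Write $\chi(C_w)=\sum_{\tilde z\in C_w}\chi(\tilde z)$. For a neighbour $w$ of $z$, \eqref{small} gives
$$
\widehat\nu(r_w)=\sum_{\tilde z}\chi(\tilde z)\Big(F_H(r_wy(\tilde z))-\frac1H\Big)\ge\frac13\chi(C_w)-\frac1H.
$$
We have $\rho_iK\gtrapprox N^{4\gamma}$ by \eqref{rhoi} and \eqref{large}. So \eqref{captured} holds for the edge between $z$ and $w$, unless $w$ belongs to the set $\mathcal R$ of neighbours with $\chi(C_w)<N^{-\gamma}\rho_i$.

\emph{Step 4: the set $\mathcal R$ is small.}
Let $\chi_0\le\chi$ be defined like $\chi$, with the additional restriction $w,w'\in\mathcal R$. Let $\xi(\tilde z)=\PP(w\in\mathcal R,\ \tilde z\in C_w)$. By independence, $\chi_0\le\xi^2/\sigma$. Using the definition of $\mathcal R$ and then H\"older's inequality,
$$
N^{-\gamma}\rho_i\ge\sum_{\tilde z\in\tau}\xi\chi\ge\sigma^{1/2}\sum_{\tilde z\in\tau}\chi_0^{3/2}\ge\Big(\frac\sigma{|\tau|}\Big)^{1/2}\Big(\sum_{\tilde z\in\tau}\chi_0\Big)^{3/2}.
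$$
Thus $\sum\chi_0\le N^{-\gamma/3}$. This sum is the probability that $(w,w')$ is good and lies in $\mathcal R\times\mathcal R$. Hence, for each $z$,
$$
\PP(w\in\mathcal R)^2\le N^{-\gamma/3}+\PP\big((w,w')\text{ is not good}\big).
$$
Average over $z$ and use \eqref{goodpairs}. Since all degrees on side $i$ agree up to a factor $\approx1$, the proportion of edges that violate \eqref{captured} is $\lessapprox N^{-\gamma^2/2}$.

Finally, at some active point at least half of the edges satisfy \eqref{captured}. These edges have $\gtrapprox R_i$ different denominators, so \eqref{mass} gives $R_i\preceq V_i$.
\end{proof}

\subsection{Common Neighbours}

\begin{lemma}\label{paths}
We have
\begin{equation}\label{pathA}
BWV_j\preceq R_i\Big(1+\frac{Q_i}{K^2}\Big).
\end{equation}
If $Y_i\ge N^{3\gamma}$, then also
\begin{equation}\label{pathB}
BWV_j\preceq R_i\bigg(1+\frac{V_i}{G_jK^2}+\frac1{G_j}\Big(\frac{QR_i}{WKR_j}\Big)^{1/2}\bigg).
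\end{equation}
\end{lemma}

\begin{proof}
By symmetry, take $i=1$ and $j=2$. Choose an edge $\ee'$ uniformly and let $\tau$ be its $2$-class. Then choose $\ee$ uniformly among the edges with $2$-class $\tau$. Let $z=(x,t)$ and $z'=(x',t')$ be the endpoints of $\ee$ and $\ee'$ on side $1$. Each triple $(z,\tau,z')$ has probability
\begin{equation}\label{atom}
\lessapprox\frac{(\rho_2M/T_2)^2}{|E|\cdot|E|/T_2}=\frac{\rho_2^2}{\rho^2T_2M^2}=\frac1{BWV_2M^2}.
\end{equation}
We shall show that, with probability $1-o(1)$, the triple lies in a small set.

\emph{Step 1: a condition on the second denominator.}
Let $a/q$ and $a'/q'$ be the fractions of $\ee$ and $\ee'$. Let $h$ be the modulus of $\tau$, let $g=g_1(z')$, and set
$$
r=\frac qh,\qquad r'=\frac{q'}h,\qquad m=\operatorname{lcm}(g,h),\qquad v=\frac{q'}m,\qquad J=\frac{hK^2}{32}.
$$
By Lemma \ref{reg}(iii), averaged over the points of $\tau$, with probability $1-o(1)$ we have
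\begin{equation}\label{coprime}
\gcd(r,q')\le N^\gamma.
\end{equation}
If $t_\tau$ is the time of any point of $\tau$, then \eqref{arc} and \eqref{class} give
\begin{equation}\label{twolines}
\|h(t-t_\tau)-a/r\|\le2h\eta,\qquad\|h(t'-t_\tau)-a'/r'\|\le2h\eta.
\end{equation}
Subtract, and multiply by the integer $rm/h$. With $\omega=rm(t-t')$ and $b=ra'$, we obtain $\|\omega+b/v\|\le4rm\eta$. Hence
\begin{equation}\label{omega}
\|n\omega+nb/v\|\le\frac1{2J}\qquad\text{for }1\le n<2Q/m.
\end{equation}

To prove \eqref{pathA}, let $\V$ consist of all integers $1\le n<2Q/m$. To prove \eqref{pathB}, let $\V$ consist of those integers $n$ for which $mn$ is the denominator of an edge at $z'$ and $\phi_{z'}(mn/g)\ge\kappa_1$. In both cases $\V\subset\{1,\dots,2v\}$. Define
$$
\mathcal S=\Big\{n\in\V:\|n\omega\|\le\frac1{2J}\Big\}.
$$
The point of this definition is that $\mathcal S$ depends only on $(z,z',q,h)$. By \eqref{omega}, and by Lemma \ref{majorant} in the second case, $v\in\mathcal S$ with probability $1-o(1)$.

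\emph{Step 2: the size of $\mathcal S$.}
By \eqref{omega}, every $n\in\mathcal S$ satisfies $\|nb/v\|\le1/J$. When \eqref{coprime} holds we have $\gcd(b,v)\le N^\gamma$, since $a'$ is coprime to $v$. As $v\le2Q_1$, this gives
\begin{equation}\label{SA}
|\mathcal S|\lesssim\gcd(b,v)+v/J\preceq1+Q_1/K^2.
\end{equation}

In the second case, condition on $\ee'$. This fixes $z',\tau,m,v,a',J$ and $\V$. Apply Lemma \ref{key} with $\phi(n)=\phi_{z'}(mn/g)$ and $\kappa=\kappa_1$. We have $|\V|\lessapprox R_1$. Also $U/\kappa\preceq V_1$ by \eqref{mass}, because $4vm/g\le8Q_1$.

Each value of $r$ has conditional probability $\lessapprox1/R_2$. Since $r,v\le2Q_2$, each residue $b=ra'\bmod v$ comes from $O(Q_2/v)$ values of $r$. Therefore
$$
\EE\big[A'(b)^2\,\big|\,\ee'\big]\lessapprox\frac{Q_2}{vR_2}\cdot\frac{vR_1}{\kappa_1J}\preceq\frac{QR_1}{G_2^2WKR_2}.
$$
At most $2\gcd(b,v)$ elements $n\in\V$ have $\|nb/v\|=0$, so $|\mathcal S|\le2\gcd(b,v)+A(b)$. By \eqref{coprime} and Markov's inequality, with probability $1-o(1)$,
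\begin{equation}\label{SB}
|\mathcal S|\preceq1+\frac{V_1}{G_2K^2}+\frac1{G_2}\Big(\frac{QR_1}{WKR_2}\Big)^{1/2}.
\end{equation}

\emph{Step 3: counting triples.}
Let $\Lambda$ be the right side of \eqref{SA} or \eqref{SB}, as appropriate. With probability $1-o(1)$, we have \eqref{coprime}, $v\in\mathcal S$ and $|\mathcal S|\preceq\Lambda$. We count the triples $(z,\tau,z')$ that can occur in this event.

There are at most $M^2$ choices for $(z,z')$. Then there are $\lessapprox R_1$ choices for $q$, and $\lessapprox1$ for its divisor $h$. These determine $m$ and $\mathcal S$. So there are $\preceq\Lambda$ choices for $v$, and hence for $q'$ and $r'$.

By \eqref{twolines}, $a/r-a'/r'$ is within $4h\eta$ of $h(t-t')$ modulo $1$. It is a multiple of $1/(rr')$, and $1/(rr')>8h\eta$, so it is now determined modulo $1$. This determines $ar'\bmod r$, and leaves at most $\gcd(r,r')\le N^\gamma$ choices for $a\bmod r$. For each of them, \eqref{twolines} places $ht_\tau$ in an arc of length $4h\eta$, which leaves $O(1)$ classes $\tau$.

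There are thus $\preceq M^2R_1\Lambda$ triples. Their total probability is $1-o(1)$, so \eqref{atom} gives $BWV_2\preceq R_1\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{count}}

By symmetry, assume that $\Theta:=R_1/R_2\ge1$. Set
$$
X=\frac Q{BW},\qquad\Gamma=\frac X{K^2}+\Big(\frac Q{WK}\Big)^{1/2}.
$$
Lemma \ref{times} gives $Y_1\gtrapprox B\Theta$. In particular $Y_1\ge N^{3\gamma}$, by \eqref{large}. Together with Lemma \ref{majorant} and the definition of $V_1$, we get
\begin{equation}\label{known}
R_2\le R_1\preceq V_1,\qquad\Theta V_1\preceq X.
\end{equation}
Hence \eqref{pathB} with $i=1$ yields
\begin{equation}\label{one}
BWV_2\preceq V_1+\Theta V_1\Gamma/G_2.
\end{equation}
We claim that
\begin{equation}\label{claim}
B\preceq1+\Gamma/W.
\end{equation}
Since $W\geq1$, this follows whenever $BW\preceq1+\Gamma$. At least one of the following four cases occurs.

\subsubsection*{Case $V_2\ge\Theta V_1$} Dividing \eqref{one} by $V_2$ gives $BW\preceq1+\Gamma$.

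\subsubsection*{Case $V_2<\Theta V_1$ and $Y_2\ge N^{3\gamma}$} Here $V_2\preceq X$. So \eqref{pathB} with $i=2$, together with \eqref{known}, gives $BWV_1\preceq V_1(1+\Gamma)$.

\subsubsection*{Case $Q_2\le X$} Now \eqref{pathA} with $i=2$, together with \eqref{known}, gives $BWV_1\preceq V_1(1+\Gamma)$.

\subsubsection*{Case $Q_2>X$ and $Y_2<N^{3\gamma}$} We have $BWV_2=BQ_2/Y_2$. So \eqref{one} and \eqref{known} give
$$
BQ_2\preceq X+\frac{X\Gamma}{G_2}\le Q_2\Big(1+\frac\Gamma{BW}\Big),
$$
and \eqref{claim} holds again.

\medskip

By \eqref{claim} and the definition of $\Gamma$, at least one of the inequalities
$$
B\preceq1,\qquad B^2W^2K^2\preceq Q,\qquad B^2W^3K\preceq Q
$$
holds. The first says that $W\preceq D$. Since $W\le K$, each of the other two implies $B^2W^5\preceq QK\le N$, that is, $W^7\preceq D^2N$. In all cases
$$
\rho^2K=W\preceq D+(D^2N)^{1/7},
$$
which proves the proposition. \qed

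\begin{thebibliography}{99}

\bibitem{Bak} R. Baker, \emph{$L^p$ maximal estimates for quadratic Weyl sums}, arXiv preprint (2021).

\bibitem{Bar} A. Barron, \emph{An $L^4$ maximal estimate for quadratic Weyl sums}, Int. Math. Res. Not. (2022).

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{B16} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016), 393--396.

\bibitem{Car} L. Carleson, \emph{Some analytic problems related to statistical mechanics}, Lecture Notes in Math. 779, Springer, 1980, 5--45.

\bibitem{CGZ} X. Cen, X. Gao and J. Zhang, \emph{A sharp regularity threshold for Schr\"odinger maximal estimates on standard tori}, arXiv:2609.29047.

\bibitem{CLS} E. Compaan, R. Luc\`a and G. Staffilani, \emph{Pointwise convergence of the Schr\"odinger flow}, Int. Math. Res. Not. (2021), no. 1; arXiv:1907.11192.

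\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, \emph{A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908, Springer, 1982, 205--209.

\bibitem{Dem} C. Demeter, \emph{Level set estimates for the periodic Schr\"odinger maximal function on $\T^1$}, arXiv:2402.01099.

\bibitem{DGL} X. Du, L. Guth and X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\R^2$}, Ann. of Math. 186 (2017), 607--640.

\bibitem{DZ} X. Du and R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019), 837--861.

\bibitem{EL} D. Eceizabarrena and R. Luc\`a, \emph{Convergence over fractals for the periodic Schr\"odinger equation}, Anal. PDE 15 (2022), 1775--1805.

\bibitem{GT} I. Gottlieb Fenves and J. H. Tan, \emph{Sharp lower bounds for the periodic maximal Schr\"odinger operator in higher dimensions}, arXiv:2609.32090.

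\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. 192 (2020), 251--307.

\bibitem{MV} A. Moyua and L. Vega, \emph{Bounds for the maximal function associated to periodic solutions of one-dimensional dispersive equations}, Bull. Lond. Math. Soc. 40 (2008), 117--128.

\bibitem{OAI} OpenAI, \emph{Endpoint convergence for the planar Schr\"odinger equation} and \emph{Endpoint pointwise convergence for the Schr\"odinger equation in higher dimensions}, preprints (2026), github.com/openai/math.

\end{thebibliography}

\end{document}
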